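\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,fullpage,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\pa}{par}
\DeclareMathOperator{\rd}{rd}

\begin{document}
\title{Hypergraph Spectral Sparsification without the $\log n$ Factor,\\ Offline and in Insertion-Only Data Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a one-pass algorithm that maintains a $(1\pm\eps)$-spectral sparsifier of a hypergraph with $n$ vertices, $m$ hyperedges and rank $r$, while storing $\frac{n}{\eps^2}\log\frac1\eps\cdot\poly(\log\log m)$ hyperedges. This removes the factor $\log n\log r$ from the bound of Cohen-Addad, Woodruff, Xie and Zhou, and it holds against an adaptive adversary. The main ingredient is a new offline theorem: every weighted hypergraph, of any rank, has a spectral sparsifier with $O(\frac{n}{\eps^2}\log\min\{n,\frac1\eps\})$ hyperedges. For constant $\eps$ the size is linear in $n$, whereas the best previous bound was $O(n\log n)$. We also show that maintaining a sparsifying subhypergraph requires $\Omega(\frac{rn}{\eps^2}\log\frac nr)$ bits, which our algorithm matches up to a factor $\log\frac1\eps\cdot\poly(\log\log m)$. Our algorithms take exponential time.
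\end{abstract}

\section{Introduction}
A spectral sparsifier replaces a weighted graph by a small reweighted subgraph with nearly the same Laplacian quadratic form. For graphs, $O(n/\eps^2)$ edges suffice \cite{BSS12}, and this is optimal \cite{CKST19}. Hypergraphs model relations among more than two objects. Their energy charges each hyperedge the square of the range of a vector on it. This energy is not a quadratic form, so the matrix arguments used for graphs do not apply.

Soma and Yoshida \cite{SY19} introduced spectral hypergraph sparsifiers. Their size was reduced in \cite{BST19,KKTY21}, and then to $O(\frac n{\eps^2}\log n\log r)$ by Jambulapati, Liu and Sidford \cite{JLS23} and by Lee \cite{Lee23}. A recent preprint of Liu and Zhang \cite{LZ26} gives $O(\frac n{\eps^2}\log n)$ and leaves open whether the remaining logarithm can be removed.

\paragraph{Data streams.}
In an insertion-only stream the hyperedges arrive one at a time, and memory is the scarce resource. Cohen-Addad, Woodruff, Xie and Zhou \cite{CWXZ25} showed that a graph stream can be sparsified while storing $\frac n{\eps^2}\poly(\log\log n)$ edges. For hypergraphs, their main theorem stores $\frac n{\eps^2}\log n\log r\cdot\poly(\log\log m)$ hyperedges, with exponential update time. Liu and Zhang observe that their offline bound removes the $\log r$. A factor $\log n$ still separates the two settings, which leads to the question:
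\begin{center}
\emph{Does a hypergraph stream really need logarithmically more stored items than a graph stream?}
\end{center}

\subsection{Our Contributions}
We show that it does not. Logarithms are in base two, and we write
\[\lambda(\eps)=\log\big(2\min\{n,1/\eps\}\big).\]

\paragraph{Streaming hypergraph sparsification.}
Our main result is the following.
\begin{theorem}[Streaming hypergraph sparsification]\label{thm:main}
Let $\eps,\delta\in(0,\frac12]$. Consider a stream of at most $m$ hyperedges of size at most $r$ on $n$ vertices, with integer weights in $[1,W]$, and let $h=\lceil\log\log(mnW/\delta)\rceil$. There is a one-pass algorithm that stores
\[O\Big(\frac n{\eps^2}\,h^3\,\lambda(\eps/h)\Big)\]
hyperedges. With probability at least $1-\delta$, after every update it outputs an $\eps$-sparsifier of the current hypergraph with $O(\frac n{\eps^2}\lambda(\eps))$ hyperedges. This holds against an adaptive adversary. The total memory in bits is at most the displayed bound times $O(r\log\frac{en}r+\log(mW))$.
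\end{theorem}
Suppose that $W=\poly(n)$, $m\ge n$ and $\delta=1/\poly(m)$, and that no hyperedge is repeated. Then $\log(mW)=O(r\log\frac{en}r)$, and the memory is
\[\frac{rn}{\eps^2}\log\frac{en}{r}\cdot\lambda(\eps)\cdot\poly(\log\log m)\ \text{ bits}.\]
The corresponding bound in \cite{CWXZ25} is $\frac{rn}{\eps^2}\log^2n\log r\cdot\poly(\log\log m)$ bits.

\paragraph{Offline hypergraph sparsification.}
Theorem~\ref{thm:main} stores fewer hyperedges than any sparsifier that was previously known to exist in general, when $\eps$ is constant and $m=\poly(n)$. It rests on a new existence theorem.
\begin{theorem}[Offline hypergraph sparsification]\label{thm:offline}
For every $\eps\in(0,\frac12]$, every hypergraph on $n$ vertices with positive real weights has an $\eps$-sparsifier with $O(\frac n{\eps^2}\lambda(\eps))$ hyperedges.
\end{theorem}
The bound is $O(n)$ for constant $\eps$. It improves on \cite{LZ26} whenever $\eps\ge n^{-o(1)}$ and is never worse. The proof does not use any earlier sparsification theorem.

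\paragraph{Adversarial robustness.}
The robust algorithm of \cite{CWXZ25} loses factors $\poly(r,\log n)$ in space, whereas robustness costs nothing in Theorem~\ref{thm:main}. The reason is that the only randomized component is an online sampler, which we analyze directly for adaptive streams (Theorem~\ref{thm:online}).

\paragraph{Lower bound.}
The dependence on $n$, $r$ and $\eps$ in our memory bound is necessary, apart from the factor $h^3\lambda(\eps/h)$.
\begin{theorem}[Space lower bound]\label{thm:lower}
Let $3\le r\le n/4$ and $n^{-1/2}\le\eps\le\frac12$. A one-pass algorithm that, with probability at least $2/3$, outputs a reweighted subhypergraph that is an $\eps$-sparsifier must use $\Omega(\frac{rn}{\eps^2}\log\frac nr)$ bits. This holds already for unit weights and distinct hyperedges.
\end{theorem}

Figure~\ref{fig:results} compares the bounds. We do not reach the ideal bound of $O(n/\eps^2)$ hyperedges: the factor $\lambda(\eps)$ remains offline, and a further $\poly(\log\log m)$ remains in the stream. Our algorithm also uses exhaustive search, so it does not replace the polynomial-time algorithm of \cite{CWXZ25}.

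\begin{figure}[htb]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}\hline
\bf Setting&\bf Reference&\bf Hyperedges\\\hline\hline
Offline&\cite{JLS23,Lee23}&$\frac n{\eps^2}\log n\log r$\\\hline
Offline&\cite{LZ26}&$\frac n{\eps^2}\log n$\\\hline
Offline&Theorem~\ref{thm:offline}&$\frac n{\eps^2}\log\min\{n,\frac1\eps\}$\\\hline\hline
Streaming&\cite{CWXZ25}&$\frac n{\eps^2}\log n\log r\cdot\poly(\log\log m)$\\\hline
Streaming&\cite{CWXZ25} with \cite{LZ26}&$\frac n{\eps^2}\log n\cdot\poly(\log\log m)$\\\hline
Streaming, robust&Theorem~\ref{thm:main}&$\frac n{\eps^2}\log\min\{n,\frac1\eps\}\cdot\poly(\log\log m)$\\\hline
\end{tabular}
\caption{Number of hyperedges stored, up to constant factors.}\label{fig:results}
\end{figure}

\subsection{Related Work}
\paragraph{Linear-size sparsifiers.}
Reis and Rothvoss obtained graph sparsifiers by repeated partial coloring \cite{RR20}. They recently used a volume argument to obtain linear-size $\ell_1$ sparsifiers \cite{RR26}; see also \cite{BKMT26}. Volume arguments are suited to sums of seminorms, such as cut functions, and we claim no novelty for the special case of cuts. The spectral energy is a sum of \emph{squared} seminorms. We keep the partial coloring iteration, find each coloring with a random linear objective as in Eldan and Singh \cite{ES18}, and justify it by a new entropy bound.

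\paragraph{Sketching tools.}
The entropy bound averages short random descriptions, as in Maurey's empirical method and the approximate description length of \cite{DG19}. The descriptions combine precision sampling and max-stability \cite{AKO11,And17} with the pivots and bunches of Thorup and Zwick \cite{TZ05}. We also use a coupling in the style of multilevel Monte Carlo \cite{Gil08} and Lepski's selection rule \cite{Lep91}.

\paragraph{Online and streaming algorithms.}
Running an online sampler in front of merge-and-reduce is due to \cite{CWZ23}. It was applied to sparsifiers in \cite{CWXZ25}, where the merge-and-reduce output also supplies the sampling probabilities. We follow that architecture. Our sampler is a variant of those in \cite{CMP20,STY24}. Goranci et al.\ \cite{GKP+26} proved robustness of online sampling for matrices and graphs, using matrix concentration. For hypergraphs we use sequential covers \cite{RST15}, built from a mistake bound like that of the second-order perceptron \cite{CCG05}.

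\section{Preliminaries}
All constants in $O(\cdot)$ are absolute.

\paragraph{Hypergraphs.}
A hypergraph $H=(V,E,w)$ has $n\ge2$ vertices, positive weights, and hyperedges of size at least two. It is connected if any two vertices are joined by a chain of intersecting hyperedges. We write $\chi_{uv}=\mathbf 1_u-\mathbf 1_v$.
\begin{definition}[Energy and sparsifier]
For $x\in\R^V$ let
\[\osc_e(x)=\max_{u,v\in e}|x_u-x_v|,\qquad Q_H(x)=\sum_{e\in E}w_e\osc_e(x)^2.\]
A reweighted subhypergraph $\widehat H$ is an \emph{$\eps$-sparsifier} of $H$ if $|Q_{\widehat H}(x)-Q_H(x)|\le\eps Q_H(x)$ for all $x$.
\end{definition}
Both $\osc_e$ and $\sqrt{Q_H}$ are seminorms. They do not change when $x$ is shifted by a constant on each connected component of $H$.

\paragraph{Adaptive streams.}
The algorithm knows $n,m,W$. An adaptive adversary chooses each hyperedge and its weight after seeing all earlier outputs and coin tosses. We write $H_t$ for the hypergraph of the first $t$ updates.

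\paragraph{Poisson samples.}
Let $x_1,\dots,x_J\in\R^V$. For each $j$, take an independent unit-rate Poisson process on $(0,\infty)$, and for each arrival $s$ create a \emph{point} $z=x_j/\sqrt s$. Give every point an independent uniformly random infinite binary string, its \emph{tag}. The resulting collection $\cP$ is the \emph{Poisson sample} of $x_1,\dots,x_J$. The mapping and superposition properties of Poisson processes give the following.
\begin{fact}\label{fact:poisson}
Let $f$ be a seminorm and $a=\sum_jf(x_j)^2$.
\begin{enumerate}
\item The positive values $f(z)$, $z\in\cP$, form a Poisson process in which the expected number of values above $y$ is $a/y^2$. So $D=\max_zf(z)$ satisfies $\Pr[D^2>y]=1-e^{-a/y}$. Given $D$, the other values form the same process restricted to $(0,D)$.
\item The union of four independent copies of $\cP$, with every point divided by $2$, is distributed as $\cP$.
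\end{enumerate}
\end{fact}

\paragraph{Two elementary estimates.}
The first lets us add up a sparse vector from a noisy copy.
\begin{fact}[Filtering]\label{fact:filter}
Suppose $y$ has at most $k$ nonzero entries and $\|\hat y-y\|_\infty\le\eta$. Then the sum of those entries of $\hat y$ that exceed $\eta$ in absolute value is within $2k\eta$ of the sum of the entries of $y$.
\end{fact}
\begin{proof}
Coordinates where $y$ vanishes are discarded. Every other coordinate contributes error at most $2\eta$, whether it is kept or discarded.
\end{proof}
The second is the self-normalized inequality of Bercu and Touati \cite{BT08}.
\begin{fact}\label{fact:mart}
Let $X_t$ be martingale differences with finite conditional variances, and let $\nu,\Xi>0$. With probability at least $1-2e^{-\Xi}$, for all $T$,
\[\Big|\sum_{t\le T}X_t\Big|\le\frac\nu2\sum_{t\le T}\big(X_t^2+\E_{t-1}X_t^2\big)+\frac\Xi\nu.\]
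\end{fact}
\begin{proof}
Since $e^{y-y^2/2}\le1+y+y^2/2$ for all real $y$, the processes $\exp(\pm\nu\sum X_t-\frac{\nu^2}2\sum(X_t^2+\E_{t-1}X_t^2))$ are supermartingales. Apply Ville's maximal inequality.
\end{proof}

\section{Offline Hypergraph Spectral Sparsifier}
Let $H$ be a connected hypergraph with $m\ge2n$ hyperedges. We study its set of \emph{energy profiles}
\[\cQ=\Big\{q\in\R^E:\ q_e=w_e\sum_{j=1}^J\osc_e(x_j)^2\text{ for some }J\text{ and }x_1,\dots,x_J,\quad\sum_eq_e\le m\Big\}.\]
This set is convex and contains $0$. We will show that any profile can be described, to average accuracy about $\sqrt{n/m}$ per coordinate, with $O(m)$ bits. A set this small cannot interpolate random values on half of the coordinates, and by duality this lets us delete a quarter of the hyperedges.

The description is built from a Poisson sample, because the law of $\max_z\osc_e(z)$ determines $q_e$. Our first task is to describe these maxima, for all hyperedges at once, with $O(1)$ bits per vertex.

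\subsection{Sketching the Largest Oscillation}
Throughout this subsection and the next lemma after it, an encoder and a decoder share a metric $\ell$ on $V$ and lengths $\ell_e\ge\max_{u,v\in e}\ell(u,v)$. Only the encoder knows $x_1,\dots,x_J$, which satisfy
\begin{equation}\label{eq:admissible}
\sum_j\osc_e(x_j)^2\le\ell_e^2\quad(e\in E),\qquad\sum_j\big(x_j(u)-x_j(v)\big)^2\le\ell(u,v)^2\quad(u,v\in V).
\end{equation}
The encoder draws their Poisson sample $\cP$. Let $D_e=\max_{z\in\cP}\osc_e(z)/\ell_e$.

Naming a point of $\cP$ would cost too many bits, so we refer to points by short prefixes of their tags. Recording all pairs of vertices would also cost too much, so we route each pair through a Thorup--Zwick hierarchy. Its higher levels have few vertices and can afford longer prefixes and finer precision. A vertex whose data are unusual is promoted to the next level. This makes the guarantee hold for all pairs in a hyperedge simultaneously, with no dependence on the rank.

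For $t\ge0$ set
\[\alpha_t=2^{-3t^2},\qquad\beta_t=2^{6t^2},\qquad\sigma_t=2^{-t^2},\qquad\theta_t=3^{-t}\sigma_t,\qquad b_t=30t^2.\]
For a string of $b_t$ bits, the points whose tags begin with that string form a \emph{$t$-bucket}.
\begin{definition}[Separation and regularity]
A seminorm $f$ is \emph{$i$-separated at scale $L$} if, for every $t\ge i$, no $t$-bucket contains two points with $f(z)>\theta_tL$. A pair of vertices $(u,v)$ is \emph{$i$-regular} if $z\mapsto|z_u-z_v|$ is $i$-separated at scale $\ell(u,v)$ and is at most $\beta_i\ell(u,v)$ on $\cP$. We let $i_e$ be the least $i$ for which $\osc_e$ is $i$-separated at scale $\ell_e$.
\end{definition}
\begin{lemma}\label{lem:regular}
We have $\Pr[i_e>i\mid D_e]=O(2^{-25i^2})$. A fixed pair fails to be $i$-regular with probability $O(2^{-12i^2})$.
\end{lemma}
\begin{proof}
Let $\sum_jf(x_j)^2\le L^2$ and condition on $\max_zf(z)$. By Fact~\ref{fact:poisson}, the number of values above $\theta_tL$ is dominated by one plus a Poisson variable of mean $\theta_t^{-2}\ge1$. So the expected number of pairs of such points is at most $2\theta_t^{-4}$. Tags are independent of values, so $i$-separation fails with probability at most $\sum_{t\ge i}2\theta_t^{-4}2^{-b_t}=O(2^{-25i^2})$. Finally, $\Pr[\max_zf(z)>\beta_iL]\le\beta_i^{-2}=2^{-12i^2}$.
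\end{proof}

\paragraph{The hierarchy.}
Give each vertex an independent \emph{height}, which is at least $t$ with probability $\alpha_t$. Each vertex $u$ orders $V$ by distance from $u$, breaking ties by a fixed rule; $u$ itself comes first. Let $\pa_t(u)$ be the first vertex in this order of height at least $t+1$. Let $B_t(u)$ consist of the vertices up to and including $\pa_t(u)$. If no vertex has height at least $t+1$, then $\pa_t(u)$ is undefined and $B_t(u)=V$. Set $V_0=V$ and
\[V_{t+1}=\{u:\ u\text{ has height}\ge t+1\}\cup\{u\in V_t:\ \pa_t(u)\text{ is defined and }(u,\pa_t(u))\text{ is not $t$-regular}\}.\]
These sets are nested, and they are empty beyond the maximum height.

\paragraph{The message.}
For each vertex $u$, the encoder sends in unary its height and the largest $t$ with $u\in V_t$. Then, for every $t$, every $u\in V_t$ and every $v\in(B_t(u)\cap V_t)\setminus\{u\}$, it sends a \emph{level-$t$ record} of the pair $(u,v)$. For each point with $|z_u-z_v|>\theta_t\ell(u,v)$, the record contains the first $b_t$ bits of the tag and the integer nearest to $(z_u-z_v)/(\theta_t\ell(u,v))$. Everything is written in a self-delimiting code. If we read unlisted points as zero, the record approximates every $z_u-z_v$ to within $\theta_t\ell(u,v)$.

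\begin{lemma}\label{lem:length}
The expected length of the message is $O(n)$.
\end{lemma}
\begin{proof}
For $t\ge1$, Lemma~\ref{lem:regular} gives $\Pr[u\in V_t]\le\alpha_t+O(2^{-12(t-1)^2})$. So the unary part has expected length $O(n)$.

Fix a pair. Its level-$t$ record would have a Poisson number of entries, of mean at most $\theta_t^{-2}$. An entry whose unrounded ratio has absolute value $y>1$ takes $O(b_t+1+\log y)$ bits, and $y$ has tail $y^{-2}$. Hence the length of this record has $L^2$ norm at most $2^{2t^2+O(t+1)}$. The length is independent of the heights.

Call $(u,v)$ a candidate if $v\in B_t(u)\setminus\{u\}$. Scanning the order of $u$ shows that the expected number of candidates is at most $n/\alpha_{t+1}$. It also shows that the expected number with both heights at least $t$ is at most $n\alpha_t\cdot\alpha_t/\alpha_{t+1}$. Any other candidate is recorded only if an endpoint $u'$ of height below $t$ lies in $V_t$. In that case $(u',\pa_{t-1}(u'))$ is not $(t-1)$-regular, which has probability $O(2^{-12(t-1)^2})$ given the heights. By Cauchy--Schwarz, the expected length of all level-$t$ records is at most
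\[n\,2^{2t^2+O(t+1)}\Big(\frac{\alpha_t^2}{\alpha_{t+1}}+\frac{2^{-6(t-1)^2}}{\alpha_{t+1}}\Big)=n\,2^{-t^2+O(t+1)}.\]
This sums to $O(n)$.
\end{proof}

The next statement is deterministic.
\begin{lemma}\label{lem:decode}
There are absolute constants $K_i=2^{6i^2+O(i+1)}$ with the following property. For each $e$ and $i\ge0$, the message determines a number $\widehat D_e^{(i)}$ such that $|\widehat D_e^{(i)}-D_e|\le K_i$ whenever $i\ge i_e$.
\end{lemma}
\begin{proof}
Rescale so that $\ell_e=1$, and fix $u_0,v_0\in e$. It suffices to estimate $\max_z|z_{u_0}-z_{v_0}|$ to within $K_i$, since we can then maximize over the pairs in $e$.

\emph{Routing the pair.} Given $u_t,v_t\in V_t$, stop if $v_t\in B_t(u_t)$ or $u_t\in B_t(v_t)$. Otherwise, let $u_{t+1}=u_t$ if $u_t\in V_{t+1}$, and let $u_{t+1}=\pa_t(u_t)$ if not. Define $v_{t+1}$ in the same way. When we do not stop, $\pa_t(u_t)$ is defined and precedes $v_t$ in the order of $u_t$, and symmetrically for $v_t$. So each endpoint moves by at most $\ell(u_t,v_t)$, and by induction $\ell(u_t,v_t)\le3^t$. The process stops at some level $t^*$. There, either $u_{t^*}=v_{t^*}$ or the pair has a level-$t^*$ record. The decoder can carry out this routing.

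Define the following vectors, indexed by $z\in\cP$:
\[d^t_z=z_{u_t}-z_{v_t},\qquad a^t_z=z_{u_t}-z_{u_{t+1}},\qquad\bar a^t_z=z_{v_t}-z_{v_{t+1}}.\]
For $t<t^*$ we have $d^t=d^{t+1}+a^t-\bar a^t$. Each \emph{step vector} $a^t,\bar a^t$ is either zero or comes from a $t$-regular pair of length at most $3^t$ that has a level-$t$ record. In particular,
\begin{equation}\label{eq:drop}
\|d^t-d^0\|_\infty\le\Delta_i:=\sum_{t'<i}2\cdot3^{t'}\beta_{t'}\qquad\text{for }t\le\min\{i,t^*\}.
\end{equation}

\emph{Marked points.} Let $i_e\le t\le t^*$ and $k_t=2t+3$. Call a point \emph{$t$-marked} if it exceeds $\sigma_t$ in absolute value in $d^0$ or in some step vector of level at most $t$. There are at most $k_t$ such vectors. Each has at most one entry above $\sigma_t=3^t\theta_t$ in any $t$-bucket: for step vectors by regularity, and for $d^0$ because $|d^0_z|\le\osc_e(z)$ and $t\ge i_e$. Hence:
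\begin{enumerate}
\item[(a)] every $t$-bucket contains at most $k_t$ points that are $t$-marked;
\item[(b)] a point that is not $t$-marked has absolute value at most $k_t\sigma_t$ in $d^t$ and, if $t<t^*$, also in $d^{t+1}$, $a^t$ and $\bar a^t$;
\item[(c)] if $t<t^*$, every $t$-marked point is $(t+1)$-marked.
\end{enumerate}
For a $t$-bucket $I$, let $S^t(I)$ be the sum of $d^t_z$ over the $t$-marked points of $I$. Put
\[\zeta_t=\sum_{t'\ge t}6k_{t'}^3\sigma_{t'}\prod_{t\le t''<t'}2k_{t''}.\]
The series converges, $\zeta_t\le\zeta_0$, and $\zeta_t=2k_t\zeta_{t+1}+6k_t^3\sigma_t$. By downward induction on $t$, we define estimates $\widehat S^t(I)$ and show that $|\widehat S^t(I)-S^t(I)|\le\zeta_t$. The formulas use only the message. The decoder applies them at every level, and the error bound is claimed only for $t\ge i_e$.

\emph{Reading a record.} Let $d$ be a step vector of level $t$, or let $d=d^{t^*}$ and $t=t^*$. Its record approximates $d$ to within $\sigma_t$. By (b), the record approximates the restriction of $d$ to the $t$-marked points to within $2k_t\sigma_t$. By (a) and Fact~\ref{fact:filter}, filtering the recorded values in $I$ gives the sum of $d$ over the $t$-marked points of $I$, with error at most $4k_t^2\sigma_t$. This defines $\widehat S^{t^*}$ and proves the base case.

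\emph{Descending one level.} Let $t<t^*$. For a $(t+1)$-bucket $I'\subseteq I$, let $T(I')$ be the sum of $d^{t+1}$ over the $t$-marked points of $I'$. By (a), (b) and (c), $|S^{t+1}(I')-T(I')|\le k_{t+1}k_t\sigma_t$. So $\widehat S^{t+1}(I')$ approximates $T(I')$ to within $\zeta_{t+1}+k_{t+1}k_t\sigma_t$. At most $k_t$ of the numbers $T(I')$ are nonzero, so Fact~\ref{fact:filter} estimates their sum. Add the estimate for $a^t$ and subtract the one for $\bar a^t$ to obtain $\widehat S^t(I)$. Its error is at most
\[2k_t(\zeta_{t+1}+k_{t+1}k_t\sigma_t)+8k_t^2\sigma_t\le\zeta_t.\]

\emph{The estimate at level $i\ge i_e$.} If $t^*\le i$, report the largest absolute value in the record of $d^{t^*}$, or zero if there is none. By \eqref{eq:drop}, this is within $1+\Delta_i$ of $\|d^0\|_\infty$.

If $t^*>i$, report $\max_I|\widehat S^i(I)|$ over the $i$-buckets. By \eqref{eq:drop}, $\widehat S^i(I)$ is within $\zeta_0+k_i\Delta_i$ of the sum of $d^0$ over the $i$-marked points of $I$. Each bucket has at most one entry of $d^0$ above $\sigma_i\le1$ in absolute value, and that entry is marked. So the largest of these sums, in absolute value, is within $k_i$ of $\|d^0\|_\infty$.

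In both cases the error is at most $K_i=\zeta_0+k_i(1+\Delta_i)$.
\end{proof}

The decoder does not know $i_e$, but it can choose among the estimates.
\begin{theorem}[Sketch of the largest oscillation]\label{thm:sketch}
There is a random message of expected length $O(n)$ that determines numbers $\widehat D_e\ge0$ with $\E[(\widehat D_e-D_e)^4\mid D_e]=O(1)$ for every $e$.
\end{theorem}
\begin{proof}
Take the least $i$ for which the intervals $[\widehat D_e^{(i')}-K_{i'},\widehat D_e^{(i')}+K_{i'}]$, $i'\ge i$, have a common nonnegative point. Let $\widehat D_e$ be the smallest such point. By Lemma~\ref{lem:decode}, $i\le i_e$. So both $\widehat D_e$ and $D_e$ lie in the interval of index $i_e$, and they differ by at most $2K_{i_e}$. By Lemma~\ref{lem:regular},
\[\E[K_{i_e}^4\mid D_e]\le K_0^4+\sum_{i\ge1}2^{24i^2+O(i)}\,2^{-25(i-1)^2}=O(1).\]
The bound on the length is Lemma~\ref{lem:length}.
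\end{proof}

\subsection{Entropy of the Energy Profiles}
We now estimate $\bar q_e=\sum_j\osc_e(x_j)^2/\ell_e^2\le1$, which is the leading coefficient of the tail of $D_e^2$. The error in Theorem~\ref{thm:sketch} is additive, so it barely affects the far tail. Reading that tail directly would have a large variance. We avoid this by coupling two samples whose large values cancel.

\begin{lemma}\label{lem:estimator}
Assume \eqref{eq:admissible} and let $M\ge2$. There is a random message of expected length $O(n)$ that determines numbers $Y_e$ with
\[\E Y_e^2=O(\log M)\qquad\text{and}\qquad|\E Y_e-\bar q_e|=O(1/M).\]
If $M=n^3$, we can further ensure that $\E Y_e=\bar q_e$.
\end{lemma}
\begin{proof}
Let $\cP_1,\dots,\cP_4$ be independent Poisson samples, and let $\cP_0$ be their union with all points halved. By Fact~\ref{fact:poisson}, all five have the same law. Send the message of Theorem~\ref{thm:sketch} for each of them, with fresh heights. Fix $e$ and drop it from the notation. The true values $D_0,\dots,D_4$ satisfy $2D_0=\max_{1\le i\le4}D_i$. Define
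\[Z=\sum_{i=1}^4\min\{\widehat D_i,M\}^2-\min\{2\widehat D_0,M\}^2.\]
Below, $(D,\widehat D)$ denotes any one of the five pairs, and $N=|\widehat D-D|$. Recall that $\Pr[D^2>y]\le1/y$.

\emph{Mean.} Let $G(y)=\min\{y,M\}^2-\min\{y,M/2\}^2$. The five estimates have the same law, so $\E Z=4\E G(\widehat D)$. The function $G$ is $2M$-Lipschitz, lies in $[0,M^2]$, and vanishes on $[0,M/2]$. Thus
\[|G(\widehat D)-G(D)|\le2MN\,\mathbf 1[D>M/4]+M^2\,\mathbf 1[N>M/4].\]
Theorem~\ref{thm:sketch} now gives
\begin{equation}\label{eq:G}
\E|G(\widehat D)-G(D)|=O(1/M),\qquad\E\big(G(\widehat D)-G(D)\big)^2=O(1).
\end{equation}
Moreover, $\E G(D)=\int_{M^2/4}^{M^2}(1-e^{-\bar q/y})\,dy=\bar q\ln4+O(M^{-2})$. So $Y=Z/(4\ln4)$ has bias $O(1/M)$.

\emph{Second moment.} If we replace the estimates in $Z$ by the true values, the largest term cancels. What remains lies between $0$ and $3\min\{D',M\}^2$, where $D'$ is the second largest of $D_1,\dots,D_4$. Since $\Pr[D'^2>y]\le6/y^2$, we have $\E\min\{D',M\}^4=O(\log M)$. Each replacement changes $Z$ by $O(N\min\{D,M\}+N^2)$. By Theorem~\ref{thm:sketch}, this has second moment $O(1+\E\min\{D,M\}^2)=O(\log M)$.

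\emph{Removing the bias when $M=n^3$.} Let $\Lip(z)=\max_{u\ne v}|z_u-z_v|/\ell(u,v)$. For each $z\in\cP_1$ with $\Lip(z)>M/2$, also send every difference $|z_u-z_v|$ that exceeds $\ell(u,v)$, rounded down to a power of $1+1/M$. This takes $O(n^2\log(M\Lip(z)))$ bits, with exponents written relative to $\ell(u,v)$. The expected number of points with $\Lip(z)>y$ is at most $n^2/y^2$. So the expected extra length is $O(1+n^4M^{-2}\log M)=O(1)$.

Let $\rd(y)$ be obtained by rounding $y\ell_e$ down to a power of $1+1/M$ and dividing by $\ell_e$. Rounding commutes with maxima, and $G$ vanishes on $[0,M/2]$. So the decoder can compute
\[S=\sum_{z\in\cP_1}G\big(\rd(\osc_e(z)/\ell_e)\big).\]
By Fact~\ref{fact:poisson}, $\E S=c\,\bar q$, where $c=\int_0^\infty G(\rd(y))\,2y^{-3}dy$. The decoder knows $c$, and $c\ge(1+1/M)^{-2}\ln4>1/2$. Therefore
\[Y=\big(Z+4S-4G(\widehat D_1)\big)/(4c)\]
is unbiased. To bound its second moment, let $P$ count the points of $\cP_1$ with $\osc_e(z)>M\ell_e/2$. It is Poisson with mean at most $4/M^2$. Since $|G(\rd(y))-G(y)|=O(M)$, we have $|S-G(D_1)|\le O(M)P+M^2(P-1)_+$, which has second moment $O(1)$. Together with \eqref{eq:G}, this gives $\E Y^2=O(\log M)$.
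\end{proof}

\begin{theorem}[Entropy of energy profiles]\label{thm:entropy}
Let $M(m)=\min\{m/n,n^3\}$. There is an absolute constant $C_0$ such that $\cQ$ is covered by $2^{C_0m}$ closed $\ell_1$-balls of radius $\xi m$, where $\xi=C_0\sqrt{n\log M(m)/m}$.
\end{theorem}
\begin{proof}
Let $q\in\cQ$ come from $x_1,\dots,x_J$. Let $\kappa_e$ be the least nonnegative integer with $q_e\le2^{\kappa_e}$. Then $\sum_e\kappa_e\le m$ and $\sum_e2^{\kappa_e}\le3m$. There are at most $4^m$ possible vectors $\kappa$, so we may fix $\kappa$ and give it to the decoder.

Put $\ell_e=(2^{\kappa_e}/w_e)^{1/2}$. Let $\ell$ be the shortest-path metric in which any two vertices of $e$ are joined by a link of length $\ell_e$. The first part of \eqref{eq:admissible} holds by the choice of $\kappa$. The second follows from the triangle inequality in $\ell_2^J$. Also, $q_e=2^{\kappa_e}\bar q_e$.

Send $\lfloor m/n\rfloor$ independent messages from Lemma~\ref{lem:estimator}, with $M=M(m)$. Let $\hat q_e$ be $2^{\kappa_e}$ times the average of their estimates $Y_e$. The expected total length is $O(m)$. The bias of $Y_e$ is either $O(n/m)$ or zero, so
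\[\E\|\hat q-q\|_1\le\sum_e2^{\kappa_e}\cdot O\Big(\sqrt{n\log M/m}+n/m\Big)=O\Big(m\sqrt{n\log M/m}\Big).\]
By Markov's inequality, there is an outcome in which both the length and the error are at most three times these bounds. The vectors $\hat q$ decoded from all strings of length $O(m)$ are the centers of the required balls.
\end{proof}

\subsection{From Entropy to Sparsifiers}
\begin{lemma}\label{lem:halve}
The hypergraph $H$ has a reweighted subhypergraph $H'$ with at most $3m/4$ hyperedges such that $|Q_{H'}-Q_H|\le\eta(m)Q_H$, where $\eta(m)=O(\sqrt{n\log M(m)/m})$.
\end{lemma}
\begin{proof}
Let $c>0$ be a small absolute constant and let $\eta=2\xi/c$. Define
\[\cK=\{u\in\R^E:\ |\langle u,q\rangle|\le\eta m\text{ for all }q\in\cQ\}.\]
For $g\in[-1,1]^E$, let $u$ maximize $\langle g,u\rangle$ over $\cK\cap[-1,1]^E$, and let $F=\{e:|u_e|<1\}$. Both $\cK$ and the cube contain $0$ in their interiors. So optimality gives $g=y+y'$, with $y$ in the normal cone of $\cK$ at $u$ and $y'$ in the normal cone of the cube at $u$. Then $y'$ vanishes on $F$ and $\langle y',u\rangle\ge0$. Hence $y$ agrees with $g$ on $F$, and
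\[\max_{u'\in\cK}\langle y,u'\rangle=\langle y,u\rangle\le\langle g,u\rangle\le m.\]
By the bipolar theorem, $y$ lies in the closure of $\eta^{-1}\operatorname{conv}(\cQ\cup-\cQ)\subseteq\eta^{-1}(\cQ-\cQ)$. By Theorem~\ref{thm:entropy}, this closure is covered by $2^{2C_0m}$ balls of $\ell_1$-radius $cm$.

Let $f=\lceil m/2\rceil$. If $|F|\ge f$, then on some set of $f$ coordinates, $g$ is within $\ell_1$-distance $2cf$ of one of these centers. For uniformly random $g$, a fixed set and a fixed center, this has probability at most $(2cf)^f/f!\le(2ec)^f$. For $c$ small enough, $2^m2^{2C_0m}(2ec)^f<1$. So for some $g$, at least $m/2$ coordinates of $u$ equal $\pm1$.

Replacing $u$ by $-u$ if needed, at least $m/4$ coordinates equal $-1$. Give $e$ the new weight $w_e(1+u_e)\ge0$. If $Q_H(x)=m$, the vector $(w_e\osc_e(x)^2)_e$ belongs to $\cQ$, so the energy of $x$ changes by at most $\eta m$. Homogeneity covers all other $x$.
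\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:offline}]
Components can be treated separately, so assume that $H$ is connected. Let $N=Cn\lambda(\eps)/\eps^2$ for a large constant $C$. Apply Lemma~\ref{lem:halve} as long as more than $N$ hyperedges remain. Each step has error below $1$, so it preserves connectivity.

For $y\ge1$ we have $\log M(yN)\le(1+\log y)\log M(N)$, and so $\eta(yN)=O(y^{-1/4}\eta(N))$. The sizes fall geometrically, so the errors of all steps sum to $O(\eta(N))$. Finally, $\log M(N)\le3\lambda(\eps)+\log C$, which gives $\eta(N)=O(\eps\sqrt{\log C/C})$. For $C$ large, the errors sum to at most $\eps/2$, and the final hypergraph is an $\eps$-sparsifier.
\end{proof}

\section{Online Hypergraph Spectral Sparsifier}
This section shortens an adaptive stream to $\frac n{\eps^2}\poly(\Gamma)$ hyperedges, where $\Gamma=\log(mnW/\delta)$. The exponent of $\Gamma$ matters little, since only its logarithm enters Theorem~\ref{thm:main}.

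Algorithm~\ref{alg:online} produces a sampled hypergraph $S_t$ and an auxiliary graph $G_t$, which has one edge inside each sampled hyperedge. Let $L_{G_t}$ be the Laplacian of $G_t$, and put
\[A_t=n^{-2}I+L_{G_t},\qquad R_t(u,v)=\chi_{uv}^\top A_t^{-1}\chi_{uv}.\]
When $e_t$ arrives, we assume that we are given a pair $u_t,v_t\in e_t$ and a number $\widetilde R_t$, both chosen before the next coin is tossed, such that
\begin{equation}\label{eq:oracle}
\max_{u,v\in e_t}R_{t-1}(u,v)\le\widetilde R_t\le6R_{t-1}(u_t,v_t).
\end{equation}
Section~\ref{sec:stream} shows how to compute them in small space.

\begin{algorithm}[htb]
\caption{Online hyperedge sampling}\label{alg:online}
\begin{algorithmic}[1]
\State $\rho\gets C\Gamma^3/\eps^2$ for a large constant $C$; $S$ and $G$ start empty
\For{each hyperedge $e_t$, of weight $w_t$}
\State Obtain $u_t,v_t,\widetilde R_t$ satisfying \eqref{eq:oracle}
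\State $p_t\gets\min\{1,\rho w_t\widetilde R_t\}$, rounded up to a power of two; $\hat w_t\gets w_t/p_t$
\State With probability $p_t$, add $e_t$ to $S$ and $\{u_t,v_t\}$ to $G$, both with weight $\hat w_t$
\EndFor
\end{algorithmic}
\end{algorithm}

Let $I_t$ indicate that $e_t$ is kept, and let $f_t=\sqrt{\hat w_t}\osc_{e_t}$. Call step $t$ \emph{risky} if $p_t<1$. Only risky steps contribute to the error
\[Q_{S_T}(x)-Q_{H_T}(x)=\sum_{t\le T}(I_t-p_t)f_t(x)^2.\]
At a risky step, $\hat w_tR_{t-1}(u,v)\le1/\rho$ for all $u,v\in e_t$.

Call $x$ \emph{normalized at time $T$} if it has mean zero on each component of $H_T$ and
\begin{equation}\label{eq:normal}
\sum_{t\le T}(I_t+p_t)f_t(x)^2=Q_{S_T}(x)+Q_{H_T}(x)=1.
\end{equation}
Weights are at least one, and two vertices of a component are joined by at most $n$ hyperedges. So Cauchy--Schwarz gives $\|x\|_2^2\le n^2Q_{H_T}(x)$ for such $x$. Also, $x^\top L_{G_t}x\le Q_{S_t}(x)$. Therefore
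\begin{equation}\label{eq:ball}
x^\top A_tx\le1\qquad\text{for all }t\le T.
\end{equation}

The set of normalized vectors depends on the coins, so we cannot fix a net in advance. Instead we fix a small family of prediction strategies. Let $\tau_k=2^{-k}\rho^{-1/2}$. A \emph{$k$-transcript} is a list of at most $4^k$ triples $(t,u,v)\in[m]\times V\times V$. It defines the predictions
\[y_t=A_{t-1}^{-1}\phi_t,\qquad\phi_t=\rho\tau_k\sum_{(t',u,v)\text{ listed},\ t'\le t}\sqrt{\hat w_{t'}}\,\chi_{uv}.\]
For a fixed transcript, $y_t$ is determined before the coin of step $t$ is tossed. There are at most $(mn^2+1)^{4^k}$ different $k$-transcripts.

\begin{lemma}\label{lem:transcript}
In every run, for every $x$ normalized at time $T$ and every $k\ge1$, there is a $k$-transcript with $f_t(x-y_t)\le\tau_k$ at all risky steps $t\le T$.
\end{lemma}
\begin{proof}
Build the list greedily, keeping the current sum $\phi$ and the current matrix $A=A_{t-1}$. At a risky step, suppose that some $b=\sqrt{\hat w_t}\chi_{uv}$ with $u,v\in e_t$ has $\langle b,x-A^{-1}\phi\rangle>\tau_k$. Then append $(t,u,v)$, which adds $\rho\tau_kb$ to $\phi$. Repeat until there is no such pair.

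The potential $2\langle\phi,x\rangle-\phi^\top A^{-1}\phi$ starts at zero. It never exceeds $x^\top Ax$, which is at most $1$ by \eqref{eq:ball}. It does not decrease when $A$ grows. Each appended triple raises it by
\[2\rho\tau_k\langle b,x-A^{-1}\phi\rangle-\rho^2\tau_k^2\,b^\top A^{-1}b\ge\rho\tau_k^2=4^{-k}.\]
So at most $4^k$ triples are appended.
\end{proof}

\begin{lemma}\label{lem:onlinecorrect}
With probability at least $1-\delta$, $S_T$ is an $\eps$-sparsifier of $H_T$ for every $T$.
\end{lemma}
\begin{proof}
All sums below run over risky steps $t\le T$. For a $k$-transcript with $k\ge1$, put $g^k_t=(f_t(y_t)-\tau_k)_+^2$, and put $g^0_t=0$. Let $\Xi_k=C'4^k\Gamma$ for a large constant $C'$, and let $\nu_k=\sqrt{\Xi_k}/\tau_k$.

Fix $k\ge1$, a $k$-transcript, and a $(k-1)$-transcript if $k\ge2$. Set $Z_t=g^k_t-g^{k-1}_t$. The martingale differences $X_t=(I_t-p_t)Z_t$ satisfy $X_t^2+\E_{t-1}X_t^2\le2(I_t+p_t)Z_t^2$. Apply Fact~\ref{fact:mart} and take a union bound. With probability at least $1-\delta$, for all $k$, all transcripts and all $T$,
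\begin{equation}\label{eq:link}
\Big|\sum_t(I_t-p_t)Z_t\Big|\le\nu_k\sum_t(I_t+p_t)Z_t^2+\Xi_k/\nu_k.
\end{equation}

Condition on this event. Let $x$ be normalized at time $T$, and take its transcripts from Lemma~\ref{lem:transcript}. Then $(f_t(x)-2\tau_k)_+^2\le g^k_t\le f_t(x)^2$, and so
\[0\le f_t(x)^2-g^k_t\le4\tau_kf_t(x).\]
This also holds for $k=0$, because \eqref{eq:ball} gives $f_t(x)\le\tau_0$. It follows that $|Z_t|\le8\tau_kf_t(x)$. By \eqref{eq:normal}, the right side of \eqref{eq:link} is at most $65\tau_k\sqrt{\Xi_k}=O(\sqrt{\Gamma/\rho})$.

Sum over $k\le k^*=\lceil\log m\rceil+1$. By Cauchy--Schwarz and \eqref{eq:normal}, the remainder satisfies
\[\sum_t|I_t-p_t|\big(f_t(x)^2-g^{k^*}_t\big)\le4\tau_{k^*}\sqrt{2m}=O(\rho^{-1/2}).\]
The total error is $O(\Gamma^{3/2}\rho^{-1/2})\le\eps/3$. By shifting and scaling, $|Q_{S_T}-Q_{H_T}|\le\frac\eps3(Q_{S_T}+Q_{H_T})$ everywhere, which implies the claim.
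\end{proof}

\begin{theorem}[Robust online sampling]\label{thm:online}
Against an adaptive adversary, with probability at least $1-\delta$, Algorithm~\ref{alg:online} maintains an $\eps$-sparsifier at all times and keeps $O(n\Gamma^4/\eps^2)$ hyperedges, each of integer weight at most $2mW$.
\end{theorem}
\begin{proof}
Condition on the event of Lemma~\ref{lem:onlinecorrect}. Testing on $\mathbf 1_u$ shows that every weighted degree in $S_t$, and hence in $G_t$, is at most $2mW$. This bounds the weights and gives $\ln(\det A_t/\det A_0)=O(n\Gamma)$. Since $p_t\le2\rho w_t\widetilde R_t$, \eqref{eq:oracle} shows that each kept hyperedge multiplies $\det A$ by
\[1+\hat w_tR_{t-1}(u_t,v_t)\ge1+\frac1{12\rho}.\]
So $O(\rho n\Gamma)$ hyperedges are kept.
\end{proof}

\section{Streaming Model}\label{sec:stream}
We feed both outputs of the sampler into deterministic merge-and-reduce structures. One approximates $S_t$ and produces the answer. The other approximates $G_t$ and supplies \eqref{eq:oracle}.

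Theorem~\ref{thm:offline} only asserts existence, so we first check that a sparsifier can be found without much extra memory. Let $s(\eta)=O(n\lambda(\eta)/\eta^2)$ be the size bound in that theorem, taken to be at least $n/\eta^2$.

\begin{lemma}[Reduction in small space]\label{lem:reduce}
Let $\eta\le\frac12$ and $\gamma\le\eta/8$. Let $B$ have $N'$ hyperedges, whose weights are multiples of $\gamma$ and at most $U\ge1$. Suppose that $\sum_{e\in B}\osc_e^2\le2Q_B$. A deterministic algorithm finds an $\eta$-sparsifier of $B$ with at most $s(\eta/4)$ hyperedges, whose weights are multiples of $\gamma$. It uses $O((N'+n)\log(nN'U/\gamma))$ additional bits.
\end{lemma}
\begin{proof}
Take an $\eta/4$-sparsifier from Theorem~\ref{thm:offline} and round its weights down to multiples of $\gamma$. This changes the energy by at most $2\gamma Q_B$, so the result is an $\eta/2$-sparsifier. Testing on the vectors $\mathbf 1_u$ shows that its weights are at most $2N'U$.

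Enumerate all weightings of $B$ by multiples of $\gamma$ in $[0,2N'U]$ with at most $s(\eta/4)$ nonzero weights. Return the first one whose relative error is at most $3\eta/4$ on every $x\in\{0,\dots,P\}^n$, where $P$ is a large polynomial in $nN'U/\gamma$. We have just seen that some weighting passes.

To see that the test suffices, take a real $x$ with $Q_B(x)>0$. Shift it to have minimum zero on each component of $B$, and scale it to have maximum $P$. Some hyperedge then has oscillation at least $P/n$, so $\sqrt{Q_B(x)}\ge\sqrt\gamma P/n$. Rounding $x$ down to the grid changes each oscillation by at most $1$. So it changes the square root of either energy by at most $N'\sqrt{2U}$. For $P$ large this is at most $\frac\eta{100}\sqrt{Q_B(x)}$, and the relative error at $x$ is at most $\eta$. We store only one weighting and one grid point at a time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
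If $m\le n/\eps^2$, store and output the whole stream. Otherwise, run Algorithm~\ref{alg:online} with accuracy $\eps/4$. Let $\Lambda$ be the smaller of $m$ and the bound on the number of kept hyperedges in Theorem~\ref{thm:online}. Abort if the sampler tries to keep more than $\Lambda$ hyperedges, or one of weight above $2mW$. Set
\[d=\max\{1,\lceil\log(\Lambda\eps^2/n)\rceil\}=O(\min\{h,\log m\}),\qquad\eta=\frac\eps{20d},\qquad N=\lceil s(\eta/4)\rceil.\]
Let $\gamma$ be the largest power of two that is at most $\eta/8$. Note that $1/\gamma\le\poly(m)$.

\emph{Merge-and-reduce.} Collect the kept hyperedges in a buffer. When it holds $N$ of them, it becomes a block of level $0$. Whenever two blocks have the same level, apply Lemma~\ref{lem:reduce} to their union, and make the result a block of the next level. A block of level $i$ represents $2^iN$ kept hyperedges, and $N\ge n/\eps^2$. So the levels are at most $d$.

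By induction, a block of level $i$ approximates the hyperedges it represents within a factor $(1\pm\eta)^i$, which lies in $1\pm\eps/10$. This also verifies the hypotheses of Lemma~\ref{lem:reduce}. Indeed, the represented hyperedges have weights in $[1,2mW]$, so any union $B$ of blocks has $\sum_{e\in B}\osc_e^2\le2Q_B$ and weights at most $U=4m^2W$. Thus the buffer and the blocks together form an $\eps/10$-sparsifier of $S_t$. A second copy of the same structure maintains an $\eps/10$-sparsifier of $G_t$, with Laplacian $\widetilde L_t$. Both guarantees are deterministic.

\emph{Sampling probabilities.} The matrix $\widetilde A=n^{-2}I+\widetilde L_{t-1}$ satisfies $\frac12A_{t-1}\preceq\widetilde A\preceq\frac32A_{t-1}$. Its eigenvalues lie between $n^{-2}$ and $\poly(mW)$, and
\[\chi_{uv}^\top\widetilde A^{-1}\chi_{uv}=\max_{x\ne0}\frac{(x_u-x_v)^2}{x^\top\widetilde Ax}.\]
Searching over integer vectors with entries bounded by $\poly(mnW)$ finds at least half of this maximum, using $O(n\log(mnW))$ bits. This gives an estimate between $\frac13R_{t-1}(u,v)$ and $2R_{t-1}(u,v)$. Let $(u_t,v_t)$ be the pair in $e_t$ with the largest estimate, and let $\widetilde R_t$ be three times that estimate. Then \eqref{eq:oracle} holds.

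\emph{Correctness.} Condition \eqref{eq:oracle} holds up to and including any step at which we abort. So Theorem~\ref{thm:online} applies to the stream stopped at that step. With probability at least $1-\delta$, we therefore never abort, and $S_t$ is always an $\eps/4$-sparsifier of $H_t$. To answer, apply Lemma~\ref{lem:reduce} with accuracy $\eps/4$ to a copy of the buffer and blocks. The output has $O(n\lambda(\eps)/\eps^2)$ hyperedges. Its distortion lies within $(1\pm\eps/4)^2(1\pm\eps/10)$, and hence within $1\pm\eps$.

\emph{Space.} The two structures hold $O(dN)=O(\frac n{\eps^2}h^3\lambda(\eps/h))$ items. A set of at most $r$ vertices takes $O(r\log\frac{en}r)$ bits, and a weight takes $O(\log(mW))$ bits. The searches use $O(dN\log(mnW))$ further bits, and $\log n=O(r\log\frac{en}r)$.
\end{proof}

The proof uses Theorem~\ref{thm:offline} only through the function $s$. For graphs we may take $s(\eta)=O(n/\eta^2)$ by \cite{BSS12}. This gives an adversarially robust algorithm that stores $O(nh^3/\eps^2)$ edges.

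\section{Lower Bound}
We pad the edges of small complete bipartite graphs with arbitrary sets of vertices. A sparsifier must keep half of the resulting hyperedges, so the algorithm must remember their padding.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $k=\max\{1,\lfloor1/(72\eps^2)\rfloor\}$. Take $\lfloor n/(4k)\rfloor\ge1$ disjoint copies of $K_{k,k}$. They have $m_0=\Omega(n/\eps^2)$ edges in total. Reserve $\lceil n/2\rceil$ other vertices as a pool. Extend each edge to a hyperedge of unit weight by adding any $r-2$ vertices from the pool. With $P=\binom{\lceil n/2\rceil}{r-2}$, this gives $P^{m_0}$ possible inputs.

We claim that an $\eps$-sparsifier keeps at least half of the hyperedges of each copy. For $k=1$, test on the indicator of an endpoint. For $k>1$, let $\Delta_{ab}$ be the new weight of the hyperedge extending the edge $ab$, minus one. Take nonnegative unit vectors $y,z\in\R^k$. Test on the vector that equals $y$ on the left side of the copy, $-z$ on the right side, and zero elsewhere. This gives
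\[\Big|\sum_{a,b}\Delta_{ab}(y_a+z_b)^2\Big|\le4\eps k.\]
Using one side at a time bounds $|\sum\Delta_{ab}y_a^2|$ and $|\sum\Delta_{ab}z_b^2|$ by $\eps k$ each. So $|y^\top\Delta z|\le3\eps k$. Splitting arbitrary unit vectors into positive and negative parts shows that the operator norm of $\Delta$ is at most $6\eps k$. Hence $\|\Delta\|_F^2\le36\eps^2k^3\le k^2/2$. Each deleted hyperedge contributes $1$ to $\|\Delta\|_F^2$, which proves the claim.

Now fix the coins of an algorithm with $b$ bits of memory, so that it succeeds on at least two thirds of the inputs. Its final state determines its output. A correct output reveals the padding of at least $m_0/2$ edges, so it is correct for at most $P^{m_0/2}$ inputs. Therefore $2^b\ge\frac23P^{m_0/2}$. Since $3\le r\le n/4$, we have $\log P\ge(r-2)\log\frac n{2r}=\Omega(r\log\frac nr)$, and the theorem follows.
\end{proof}

\end{document}
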